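\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm,hyperref}

\swapnumbers
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Theorem}[Lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{Miniremark}[Lemma]{}
\newtheorem{Definition}[Lemma]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}

\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Der}{D}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbf{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\Haus}[1]{\mathscr{H}^{#1}}
\newcommand{\Leb}[1]{\mathscr{L}^{#1}}

\title{A two-point inequality and a priori curvature estimates for varifolds of any dimension and codimension}
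\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Calder\'on--Zygmund estimate for integral varifolds. If the mass ratios are bounded and the mean curvature is in $L\log L$, then the second fundamental form satisfies a local a priori bound in weak $L^1$. More precisely, outside a set of measure $O(r)$ the varifold is covered by $O(r^{-m})$ graphs of curvature at most $1/r$. Dimension, codimension and multiplicity are arbitrary, and nothing is assumed about stability, topology or singularities. For stationary varifolds the bound depends only on the mass. The exponent is optimal, and the corresponding $L^1$ bound fails for smooth surfaces of bounded mean curvature. The proof rests on a two-point inequality for the first variation of an arbitrary varifold, which shows that the tangent plane has half a derivative in $L^2$. This inequality also bounds the $(m-1)$ dimensional measure of the set where a stationary integral $m$ varifold has non-integer density.
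\end{abstract}

\paragraph{\small MSC-classes 2020.}{\small 49Q15, 49Q20, 53A07, 53A10, 35B45.}

\section{Introduction}

\paragraph*{General setting.} Throughout, $1\le m<n$ are integers. By a theorem of Menne \cite{Men13}, an $m$ dimensional integral varifold $V$ with locally bounded first variation is almost covered by countably many submanifolds of class $2$; see also \cite{Sch04,San19b}. Their second fundamental forms agree almost everywhere on overlaps and define the \emph{approximate second fundamental form} $\mathbf{b}_V$. When the mean curvature $\mathbf{h}(V,\cdot)$ is bounded, Santilli \cite{San19a} proved a Lusin (N) condition for the normal bundle of $\spt\|V\|$. He deduced that $\mathbf{b}_V$ accounts for all the curvature of this bundle, and he compared these varieties with Sobolev functions.

These theorems show that the curvature exists, but they do not say how large it is. For a function, the Hessian is bounded in weak $L^1$ by the $L^1$ norm of the Laplacian \cite{CZ52}. A varifold has many sheets, which may cross, branch, or be joined by any number of small necks, and all of this creates curvature that the mean curvature does not record. We show that a weak type estimate holds nevertheless.

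\begin{Definition}\label{def}
Let $\Omega\subseteq\R^n$ be open and $V\in\mathbf{V}_m(\Omega)$. We say that $V$ has \emph{mass ratios at most $\Lambda$} if $\|V\|(\Omega\cap\B(a,r))\le\Lambda r^m$ for all $a\in\R^n$ and $r>0$. We put
\[
\K_1(V)=(\|V\|+\|\delta V\|)(\Omega),\qquad
\K(V)=\int 1+|\mathbf{h}(V,\cdot)|\log(2+|\mathbf{h}(V,\cdot)|)\,d\|V\|,
\]
with $\K(V)=\infty$ unless $\|\delta V\|$ is a Radon measure absolutely continuous with respect to $\|V\|$. An \emph{$r$-graph} is an isometric image of the graph of a function $g:\R^m\to\R^{n-m}$ of class $1$ with $\Lip g\le1$ and $\Lip\Der g\le1/r$.
\end{Definition}

\begin{Theorem}[Weak type estimate]\label{main}
Suppose $V$ is an $m$ dimensional integral varifold in $\U(0,2)\subseteq\R^n$ with mass ratios at most $\Lambda$. There is $C=C(n,\Lambda)$ with the following properties.
\begin{enumerate}
\item If $\K(V)<\infty$ and $0<r\le1$, there is a union $Z$ of at most $C\K(V)r^{-m}$ $r$-graphs such that
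\[
\|V\|(\B(0,1)\sim Z)\le C\,\K(V)\,r .
\]
Consequently
\[
\|V\|\big(\B(0,1)\cap\{\|\mathbf{b}_V\|>t\}\big)\le C\,\K(V)\,t^{-1}\quad\text{for all }t>0 .
\]
\item If only $\K_1(V)<\infty$, there is such a union of at most $C\K_1(V)r^{-m}$ $r$-graphs with $\|V\|(\B(0,1)\sim Z)\le C\K_1(V)\,r\log(2/r)$. Consequently $\int_{\B(0,1)}\|\mathbf{b}_V\|^p\,d\|V\|\le C(n,\Lambda,p)\K_1(V)$ for $0<p<1$.
\end{enumerate}
\end{Theorem}

For bounded mean curvature the monotonicity formula controls the mass ratios, and we obtain the following.

\begin{Corollary}\label{bounded}
If $V$ is an $m$ dimensional integral varifold in $\U(0,3)\subseteq\R^n$ with $\|\delta V\|\le h\|V\|$ and $\|V\|(\U(0,3))\le M$, then
\[
\sup_{t>0}\ t\,\|V\|\big(\B(0,1)\cap\{\|\mathbf{b}_V\|>t\}\big)\le C(n,h,M).
\]
\end{Corollary}

For $m\ge2$ this is optimal. The rate $1/t$ is attained by a family of minimal surfaces of bounded area, and $\int\|\mathbf{b}_V\|\,d\|V\|$ cannot be bounded in terms of $n$, $h$ and $M$; see \ref{scherk} and \ref{notL1}.

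The usual a priori estimates need more than a mass bound. They assume almost unit density \cite{All72}, stability \cite{SS81}, a genus bound \cite{Ilm95}, or a minimizing property, as in the weak $L^7$ estimate of Naber and Valtorta for hypersurfaces \cite{NV20} and the $L^2$ estimate of Lihn for minimizers modulo $2$ \cite{Lih26}. For stationary integral varifolds, the recent preprints \cite{OAI26a,OAI26b} prove almost everywhere regularity and the bound $m-1$ for the dimension of the singular set. Those two statements give no bound on the curvature, as they are vacuous for a smooth minimal submanifold, and almost everywhere regularity fails for bounded mean curvature \cite[6.1]{Bra78}. We do not use them.

Our second result is the source of the estimate. It needs neither integrality nor rectifiability. We identify planes with orthogonal projections.

\begin{Theorem}[Half a derivative for the tangent plane]\label{half}
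Suppose $V\in\mathbf{V}_m(\U(0,2))$ has mass ratios at most $\Lambda$ and $r>0$. Then
\[
\iint_{p,q\in\B(0,3/2),\ |p-q|\le r}\|S-T\|^2\,dV(p,T)\,dV(q,S)\le C(n)\,\Lambda\,\K(V)\,r^{m+1}.
\]
The same holds with $\K(V)$ replaced by $\K_1(V)\log(2+1/r)$.
\end{Theorem}

Two perpendicular families of $N$ evenly spaced hyperplanes in $\R^{m+1}$ show that both the power of $r$ and the product $\Lambda\K(V)$ are sharp. For integral varifolds, Brakke \cite[5.7]{Bra78} proved that the quadratic tilt-excess is $o(r)$ at almost every point, and Menne \cite{Men12,Men13} obtained better pointwise rates. Theorem \ref{half} is a uniform bound in the mean, so it also sees the singular set.

\begin{Corollary}\label{junction}
If $V$ is as in \ref{bounded}, then
\[
\Haus{m-1}\big(\B(0,1)\cap\{a:\bm{\Theta}^m(\|V\|,a)\notin\mathbf{Z}\}\big)\le C(n,h,M).
\]
\end{Corollary}

For instance, the total size of the triple junctions is bounded by the mass. The estimates of \cite{NV20} concern points at which $V$ is far from flat at \emph{all} scales between $r$ and $1$. Here one scale suffices (see \ref{nonflat}), so junctions hidden near a plane of higher multiplicity are counted as well.

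We now outline the proofs. In Section \ref{sec:two} we test the first variation with a vector field generated by the varifold itself. The resulting double integral splits into a positive definite part and a part with pointwise nonnegative integrand, and the latter controls $\|S-T\|^2$. This gives \ref{half}. In particular, at scale $r$ most balls are flat, and there $V$ is close to the graph of a multiple valued function. In Section \ref{sec:obstacle} we order the components of this function and replace each of them by the solution of an obstacle problem. The set where the two differ is bounded by the quadratic tilt-excess plus a term that is linear in the distance between the sheets. The linear terms are too large to be estimated one at a time. In Section \ref{sec:global} we show that they cancel, up to quadratic errors, when summed over a partition of unity.

Several ideas are borrowed. Testing a conservation law against a potential of its own density is the principle of the interaction Morawetz estimates \cite{CKSTT04}. Related gains for positive divergence-free tensors are due to Serre \cite{Ser18}, and in codimension one our inequality was suggested by Reilly's formula \cite{Rei77} applied to the Newtonian potential of $\|V\|$. Obstacle problems were used to prove weak type inequalities by Ouyang, Spector and Stockdale \cite{OSS26}, in the linear setting of Riesz transforms. The test field in Section \ref{sec:obstacle} is of the kind used in barrier principles for varifolds, cf.\ \cite{Whi16}.

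\section{Preliminaries}

We use the notation of \cite{Fed69,All72}. Thus $\U(a,r)$ and $\B(a,r)$ are open and closed balls, $\bullet$ is the inner product, $\sim$ is the set difference, and $\bm{\alpha}(m)$ is the volume of the unit ball. For linear and bilinear maps $\|\cdot\|$ is the operator norm. We abbreviate $B_t=\R^m\cap\B(0,t)$. Whenever a varifold is called $W$ we write
\[
\mu=\|W\|,\quad\nu=\|\delta W\|,\quad
\M_W(r)=r^{-m-1}\iint_{|p-q|\le r}\|S-T\|^2\,dW(p,T)\,dW(q,S).
\]
We fix a smooth $\theta:\R\to[0,1]$ with $\theta(t)=1$ for $t\le1/2$ and $\theta(t)=0$ for $t\ge1$.

\subsection*{First variation}

Let $W$ be an integral varifold in $\R^n$ such that $\nu$ is a Radon measure.

\begin{Miniremark}\label{lipfield}
If $X$ is a Lipschitzian vector field with compact support, its tangential divergence exists $\mu$ almost everywhere and
\[
\Big|\int\Div_SX\,dW\Big|\le\int|X|\,d\nu .
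\]
Indeed, the mollifications of $X$ converge uniformly and are equi-Lipschitzian, so their tangential derivatives converge weakly$^*$ in $L^\infty$ on each submanifold of class $1$.
\end{Miniremark}

\begin{Miniremark}\label{lower}
Let $D(W)$ be the set of $p$ with $\mu(\B(p,t))\ge\frac13\bm{\alpha}(m)t^m$ for $0<t\le1$. By monotonicity \cite[5.1]{All72}, it contains every $p$ with $\bm{\Theta}^m(\mu,p)\ge1$ such that $\nu(\B(p,t))\le\mu(\B(p,t))$ for $0<t\le1$. Hence Besicovitch's covering theorem gives
\[
\mu(E\sim D(W))\le C(n)\,\nu(\{p:\dist(p,E)\le1\})\quad\text{for }E\subseteq\R^n .
\]
\end{Miniremark}

\subsection*{Approximation by multiple valued functions}

Here points of $\R^n=\R^m\times\R^{n-m}$ are written $(x,y)$, and $P=\R^m\times\{0\}$.

\begin{Miniremark}\label{graphs}
We refer to \cite{Alm00,DS11} for $Q$ valued functions and their metric $\mathscr{G}$. The domain of a Lipschitzian $Q$ valued function $u$ splits into countably many Borel sets on which its values $u_1,\dots,u_Q$ are Lipschitzian functions. Formulas involving $\Der u_i$ are understood almost everywhere on these sets. Let $\mu_u$ be the area measure of the graph, counted with multiplicity. The area element of the $i$-th sheet is $\mathscr{J}_i=1+O(|\Der u|^2)$, and its metric tensor differs from the identity by $O(|\Der u|^2)$. So if $X=(X',X'')$ is a Lipschitzian vector field and $X_i(x)=X(x,u_i(x))$, then along that sheet
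\begin{equation}\label{div}
\mathscr{J}_i\Div_SX=\Div X_i'+\Der X_i''\bullet\Der u_i+O\big((\Lip X)|\Der u|^2\big),
\end{equation}
with a constant depending on $n$ and $\Lip u$.

Tangent planes and tangential derivatives with respect to $\mu$ and $\mu_u$ agree almost everywhere for the common part $\mu\wedge\mu_u$. Therefore replacing $\mu$ by $\mu_u$ changes the integral of an expression in these quantities by at most its supremum times the total variation $|\mu-\mu_u|$.
\end{Miniremark}

The next theorem goes back to Almgren \cite[\S3]{Alm00} and Brakke \cite[5.4]{Bra78}. The form below is a special case of Menne's \cite[3.15]{Men10}, \cite[5.7]{Men12}, with the exceptional set estimated by Besicovitch's theorem.

\begin{Theorem}\label{ABM}
Given a positive integer $Q$, $\Lambda<\infty$ and $0<d<1$, there are $\epsilon>0$ and $C<\infty$ with the following property. Let $H_t=B_{10}\times\B(0,t)$, and let $W$ be an integral varifold in $\R^n$ with mass ratios at most $\Lambda$ such that
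\begin{gather*}
|\mu(H_d)-Q\bm{\alpha}(m)10^m|\le\epsilon,\qquad\mu(H_{2d}\sim H_{d/2})\le\epsilon,\\
e=\int_{\U(0,35)}\|S-P\|^2\,dW+\nu(\U(0,35))\le\epsilon .
\end{gather*}
Then there are a Borel set $G\subseteq B_{10}$ and a $Q$ valued function $u$ on $G$, with values in $\B(0,d)$ and $\Lip u\le1$, such that $\mu$ and $\mu_u$ agree on $G\times\B(0,d)$ and
\[
\Leb{m}(B_{10}\sim G)+\mu\big((B_{10}\sim G)\times\B(0,d)\big)\le Ce .
\]
\end{Theorem}

\begin{Lemma}\label{sheets}
Given $\Lambda$, let $Q_0$ be the least integer exceeding $2^m\Lambda/\bm{\alpha}(m)$ and let $\gamma=1/(100Q_0)$. There are $\epsilon_0>0$ and $C$, depending on $n$ and $\Lambda$, with the following property. If $W$ is an integral varifold in $\R^n$ with mass ratios at most $\Lambda$ and
\[
\int_{\U(0,50)}\|S-P\|^2\,dW+\nu(\U(0,50))\le e\le\epsilon_0,
\]
then there are $0\le Q\le Q_0$, a set $Y\subseteq\R^{n-m}$ of at most $Q$ points, and a $Q$ valued function $u$ on $B_{10}$ with $\Lip u\le C$, such that
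\begin{enumerate}
\item for every $x$, each of the sets $Y$ and $\{u_1(x),\dots,u_Q(x)\}$ lies within distance $\gamma$ of the other;
\item $|\mu-\mu_u|(B_{10}\times\B(0,10))+\int_{B_{10}}|\Der u|^2\le Ce$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Otherwise there are $W_k$ and $e_k\to0$ for which the conclusion fails with $C=k$. By \cite[6.4]{All72} a subsequence converges in $\U(0,50)$ to a stationary integral varifold with tangent plane $P$ almost everywhere. This limit is a locally finite sum of planes parallel to $P$ with integer multiplicities \cite[3.6]{Alm00}. Let $Y$ be the set of their heights in $\B(0,10)$. The corresponding multiplicities have sum $Q\le Q_0$. Choose $0<d<\gamma$ so that no other height is within $3d$ of a point of $Y$.

For large $k$ we apply \ref{ABM} around each point $(0,y)$ with $y\in Y$. We extend the resulting functions to $B_{10}$ by \cite[Theorem 1.7]{DS11}, retract their values onto $\B(y,d)$, and let $u$ be their union. Then (1) holds. Inside the slabs $B_{10}\times\B(y,d)$ the variation $|\mu_k-\mu_u|$ is at most $Ce_k$. Since $|\Der u_i|\le C\|S-P\|$ on the graph, also $\int|\Der u|^2\le Ce_k$. The rest of $B_{10}\times\B(0,10)$ has positive distance from the support of the limit. So for large $k$ it misses $D(W_k)$, and its measure is at most $Ce_k$ by \ref{lower}. All these constants are independent of $k$, a contradiction.
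\end{proof}

\subsection*{Truncation of Sobolev functions}

\begin{Miniremark}\label{trunc}
(\cite{Liu77}, \cite[Proposition A.2]{FJM02}) If $w\in W^{2,2}(\R^m)$ and $\lambda>0$, there is a function $w_\lambda$ of class $1$ such that $\sup|w_\lambda|$, $\Lip w_\lambda$ and $\Lip\nabla w_\lambda$ are at most $\lambda$, and
\[
\Leb{m}(\{w\ne w_\lambda\})\le C(m)\lambda^{-2}\|w\|_{W^{2,2}}^2 .
\]
\end{Miniremark}

\section{A two-point inequality for the first variation}\label{sec:two}

In this section $C$ depends only on $n$, unless other arguments are shown.

\begin{Miniremark}\label{angles}
For $T,S\in\mathbf{G}(n,m)$ choose orthonormal bases $t_i$ of $T$ and $s_i$ of $S$ with $t_i\bullet s_j=c_i\delta_{ij}$ and $0\le c_i\le1$. The spaces $\Pi_i=\operatorname{span}\{t_i,s_i\}$ are mutually orthogonal. We have $(T-S)^2=\sum_i(1-c_i^2)\Pi_i$, with $\dim\Pi_i=2$ when $c_i<1$. We put
\[
\beta_i=\tfrac34(1-c_i^2),\qquad J=\prod_j(1-\beta_j),\qquad J_i=\prod_{j\ne i}(1-\beta_j).
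\]
\end{Miniremark}

\begin{Lemma}\label{pd}
There is a continuous map $F$ from $\mathbf{G}(n,m)\times\R^n$ into a Euclidean space, linear in the second variable, such that
\[
\sum_ic_iJ_i(t_i\bullet\xi)(s_i\bullet\xi)=F(T,\xi)\bullet F(S,\xi).
\]
\end{Lemma}

\begin{proof}
For $I\subseteq\{1,\dots,m\}$ let $t_I$ be the ordered exterior product of the $t_i$ with $i\in I$. The tensor
\[
F_l(T,\xi)=\sum_{\operatorname{card}I=l}t_I\otimes(t_I\,\llcorner\,\xi)\in\textstyle\bigwedge_l\R^n\otimes\bigwedge_{l-1}\R^n
\]
does not depend on the orthonormal basis of $T$. Since $t_I\bullet s_{I'}$ equals $\prod_{i\in I}c_i$ for $I=I'$ and vanishes otherwise,
\[
F_l(T,\xi)\bullet F_l(S,\xi)=\sum_ic_i(t_i\bullet\xi)(s_i\bullet\xi)\sum_{\operatorname{card}I=l-1,\ i\notin I}\ \prod_{j\in I}c_j^2 .
\]
As $J_i=4^{1-m}\prod_{j\ne i}(1+3c_j^2)$, we may take for $F$ the direct sum of the maps $(4^{1-m}3^{l-1})^{1/2}F_l$ for $l=1,\dots,m$.
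\end{proof}

\begin{Lemma}\label{algebra}
If $w\in\R^n$, $|w|\le1$ and $L=\mathbf{1}-(m+1)w\otimes w$, then
\[
\trace\big((T-S)^2L\big)+\tfrac43\sum_ic_i(1-J_i)\,L(t_i)\bullet s_i\ \ge\ (m+1)(1-|w|^2)\|S-T\|^2 .
\]
\end{Lemma}

\begin{proof}
Let $w_i=\Pi_i(w)$. The left side equals $\frac43\big(A-(m+1)\sum_iA_i\big)$, where
\[
A=\sum_i\big(2\beta_i+(1-J_i)c_i^2\big),\qquad
A_i=\beta_i|w_i|^2+(1-J_i)c_i(t_i\bullet w)(s_i\bullet w).
\]
We have $(t_i\bullet w)(s_i\bullet w)\le\frac14((t_i+s_i)\bullet w)^2\le\frac12(1+c_i)|w_i|^2$. Also $\frac12c_i(1+c_i)\le1-\beta_i$, the difference being $\frac14(1-c_i)^2$. The identity
\begin{equation}\label{J}
\beta_i+(1-J_i)(1-\beta_i)=1-J
\end{equation}
now gives $\sum_iA_i\le(1-J)|w|^2$.

From $c_i^2=1-\beta_i-\frac13\beta_i$ and \eqref{J} we get
\[
A=m(1-J)+\tfrac23\sum_i\beta_i+\tfrac13\sum_i\beta_iJ_i .
\]
Let $N$ be the number of successes in $m$ independent trials with probabilities $\beta_i$. Then $\sum\beta_i$ is the mean of $N$, while $\sum\beta_iJ_i$ and $1-J$ are the probabilities of $N=1$ and of $N\ge1$. Since $\frac23N+\frac13 1_{\{N=1\}}\ge1_{\{N\ge1\}}$, it follows that $A\ge(m+1)(1-J)$. Finally $\frac43(1-J)\ge\frac43\max_i\beta_i=\|S-T\|^2$.
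\end{proof}

\begin{Theorem}[Two-point inequality]\label{twopoint}
Suppose $W\in\mathbf{V}_m(\R^n)$ has compact support, $\epsilon>0$, $\rho(z)=(\epsilon^2+|z|^2)^{1/2}$ and
\[
X_\epsilon(p)=\int\frac{(2S^\perp+\frac43S)(p-q)}{\rho(p-q)^{m+1}}\,dW(q,S).
\]
Then
\[
(m+1)\iint\frac{\epsilon^2\,\|S-T\|^2}{\rho(p-q)^{m+3}}\,dW(p,T)\,dW(q,S)\le\int\Div_TX_\epsilon(p)\,dW(p,T).
\]
\end{Theorem}

\begin{proof}
The differential of $z\mapsto\rho^{-m-1}z$ is
\[
L(z)=\rho^{-m-1}\big(\mathbf{1}-(m+1)w\otimes w\big),\qquad w=z/\rho,\qquad 1-|w|^2=\epsilon^2/\rho^2 .
\]
It is symmetric and even in $z$. Below, $L$ is evaluated at $p-q$ and double integrals are taken with respect to $dW(p,T)\,dW(q,S)$. Interchanging $(p,T)$ with $(q,S)$ and using $TS^\perp+ST^\perp=(T-S)^2$, we find
\begin{equation}\label{sym}
\begin{aligned}
\int\Div_TX_\epsilon\,dW&=\iint2\trace(TS^\perp L)+\tfrac43\trace(TSL)\\
&=\iint\trace\big((T-S)^2L\big)+\tfrac43\sum_ic_i\,L(t_i)\bullet s_i .
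\end{aligned}
\end{equation}

Next, $\rho^{-m-1}z$ is a positive multiple of $-\int_0^\infty t^{(m-3)/2}\exp(-t\epsilon^2)\nabla\exp(-t|z|^2)\,dt$. Gaussians have positive Fourier transform, so
\[
L(z)=\int\cos(z\bullet\xi)\,\xi\otimes\xi\,d\sigma(\xi)
\]
for a nonnegative measure $\sigma$ with $\int|\xi|^2d\sigma=\trace L(0)<\infty$. By \ref{pd},
\[
\iint\sum_ic_iJ_i\,L(t_i)\bullet s_i=\int\Big|\int\exp(\mathbf{i}\,p\bullet\xi)F(T,\xi)\,dW(p,T)\Big|^2d\sigma(\xi)\ge0 .
\]
We subtract $\frac43$ times this quantity from \eqref{sym} and apply \ref{algebra}.
\end{proof}

The kernel of $X_\epsilon$ has the critical size $|p-q|^{-m}$, so a direct estimate loses a factor $\log(1/\epsilon)$. The next lemma recovers this loss.

\begin{Lemma}\label{field}
Suppose in addition that $\spt\mu\subseteq\B(0,2)$, that $W$ has mass ratios at most $\Lambda$, and that $\nu$ is finite. For $p\in\B(0,2)$, $T\in\mathbf{G}(n,m)$ and $0<s\le1$,
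\[
|X_\epsilon(p)|\le C\Lambda\log(2/s)+Cs^{1/4}R(p,T),
\]
where
\[
R(p,T)=\int\rho(p-q)^{3/4-m}\,d\nu(q)+\int\rho(p-q)^{-m-1/4}\|S-T\|\,dW(q,S).
\]
If $s\le\epsilon$, the term containing $R$ may be omitted.
\end{Lemma}

\begin{proof}
Regard $z=q-p$, $\rho=\rho(z)$ and $\vartheta=\theta(\rho/s)$ as functions of $q$, and note that $\vartheta\le(s/\rho)^{1/4}$. The mass ratio bound gives $\int(1-\vartheta)\rho^{-m}d\mu\le C\Lambda\log(2/s)$. If $s\le\epsilon$ then $\vartheta=0$ and we are done. It remains to estimate the part of the integral carrying the factor $\vartheta$.

The function $G=\int_\rho^\infty\theta(t/s)t^{-m}dt$ satisfies $\nabla G=-\vartheta\rho^{-m-1}z$ and $0\le G\le4s^{1/4}\rho^{3/4-m}$. Testing $\delta W$ with $G$ times a constant vector gives
\[
\Big|\int\vartheta\rho^{-m-1}S(z)\,dW(q,S)\Big|\le4s^{1/4}R(p,T).
\]

For the normal part let $a=(\epsilon^2+|T^\perp(z)|^2)^{1/2}$, so that $|S^\perp(z)|\le a+\|S-T\|\rho$. The second summand contributes at most $s^{1/4}R(p,T)$. For the first we use the field $Y=(a+\rho)^{-m}T(z)$. It satisfies $|Y|\le\rho^{1-m}$ and $\|\Der Y\|\le C\rho^{-m}$. Since $|T(z)|^2=\rho^2-a^2$,
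\[
\Div_TY=m\,a\,\rho^{-1}(a+\rho)^{-m}\ge2^{-m}a\rho^{-m-1}.
\]
Therefore
\[
2^{-m}\vartheta a\rho^{-m-1}\le\Div_S(\vartheta Y)+C\vartheta\rho^{-m}\|S-T\|+Cs^{-m}1_{\B(p,s)} .
\]
The $W$ integral of the right side is at most $Cs^{1/4}R(p,T)+C\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{half}]
Let $W=\eta^2V$, where $0\le\eta\le1$ is a fixed smooth function with compact support in $\U(0,2)$ and $\eta=1$ on $\B(0,3/2)$. It suffices to bound $\M_W(r)$. Trivially $\M_W(r)\le\Lambda\mu(\R^n)/r$, which settles the case $r\ge1$. For $r\le1$, Theorem \ref{twopoint} gives
\begin{equation}\label{MX}
\M_W(r)\le C\int|X_r|\,d\nu .
\end{equation}
Since $\nu(\R^n)\le C\K_1(V)$, the second assertion follows from \ref{field} with $s=\epsilon=r$.

Now let $K=\K(V)<\infty$. Then $\nu\le f\mu$ with $f=|\mathbf{h}(V,\cdot)|+2|\nabla\eta|/\eta$, and $\int1+f\log(2+f)\,d\mu\le CK$. We apply \ref{field} with $\epsilon=r$ and $s=(1+f(p))^{-4}$, multiply by $f(p)$, and integrate with respect to $W$. By \eqref{MX},
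\[
\M_W(r)\le C\Lambda K+C\int R\,dW .
\]
The first term of $R$ has integral at most $C\Lambda\nu(\R^n)\le C\Lambda K$. For the second, let $r_k=2^kr$ and sum over the $k\ge0$ with $r_k\le8$. By the Cauchy--Schwarz inequality its integral is at most
\[
C\sum_kr_k^{-m-1/4}\iint_{|p-q|\le r_k}\|S-T\|\le C\sum_kr_k^{1/4}\big(\Lambda K\,\M_W(r_k)\big)^{1/2}.
\]
For $r_0>0$ the number $M^*=\sup_{r\ge r_0}\M_W(r)$ is finite, and we have shown that $M^*\le C\Lambda K+C(\Lambda KM^*)^{1/2}$. Hence $M^*\le C\Lambda K$, independently of $r_0$.
\end{proof}

\begin{Corollary}\label{nonflat}
Let $V$ be as in \ref{half}, let $\delta>0$, and put
\[
E(a,r)=r^{-2m}\iint_{p,q\in\B(a,r)}\|S-T\|^2\,dV(p,T)\,dV(q,S).
\]
For $0<r\le1/2$ the set $\B(0,1)\cap\{E(\cdot,r)>\delta\}$ is covered by at most $C\Lambda\K(V)\delta^{-1}r^{1-m}$ balls of radius $2r$. Moreover
\[
\Haus{m-1}\big(\B(0,1)\cap\{a:\liminf_{r\to0}E(a,r)>\delta\}\big)\le C\Lambda\K(V)\delta^{-1}.
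\]
\end{Corollary}

\begin{proof}
Take a maximal disjoint family of balls of radius $r$ centred in the first set. Each contributes at least $\delta r^{2m}$ to the integral in \ref{half} at radius $2r$, which bounds their number. The second set is contained in the increasing union of the sets where $E(\cdot,r)>\delta$ for all $r\le1/k$. The covering bounds the measure of each of these.
\end{proof}

\begin{proof}[Proof of Corollary \ref{junction}]
By monotonicity, the restriction of $V$ to $\U(0,2)$ has mass ratios at most $\Lambda=\Lambda(n,h,M)$. By Almgren's stratification \cite{Alm00,Whi97}, $\Haus{m-1}$ almost every point of $\spt\|V\|$ has a tangent cone invariant along an $m-1$ dimensional subspace. Such a cone is a sum of half-planes, so its density lies in $\frac12\mathbf{Z}$.

The stationary integral cones whose density lies in $\frac12+\mathbf{Z}$ and is at most $\Lambda/\bm{\alpha}(m)$ form a compact family. None of them has a constant tangent plane, since it would then be an integer multiple of a plane. So $E(0,1)\ge2\delta$ on this family for some $\delta=\delta(n,\Lambda)>0$. Hence $\liminf_{r\to0}E(a,r)>\delta$ whenever $a\in\B(0,1)$ and $\bm{\Theta}^m(\|V\|,a)\in\frac12+\mathbf{Z}$, and \ref{nonflat} applies.
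\end{proof}

\section{An obstacle problem for the sheets}\label{sec:obstacle}

The following lemma is the local form of \ref{main}. It is essential that the integral in its conclusion appears without absolute values.

\begin{Lemma}\label{local}
Suppose $1\le Q\le L<\infty$, $0<e\le1$, $W$ is an integral varifold in $\R^n$ with $\nu$ finite, and $O\subseteq\R^{n-m}$ is open and bounded. Assume the following.
\begin{enumerate}
\item $u$ is a $Q$ valued function on $B_{10}$ with $\Lip u\le L$, its values have distance at least $1/L$ from $\R^{n-m}\sim O$, and
\[
(|\mu-\mu_u|+\nu)(B_{10}\times O)+\int_{B_{10}}|\Der u|^2\le Le .
\]
\item $\phi=\zeta^4$, where $\zeta\ge0$ is smooth on $\R^m$, $\spt\zeta\subseteq B_2$, $\zeta\ge1/L$ on $B_1$, and $\|\zeta\|_{C^2}\le L$.
\item $\psi(y)=|y|-\Gamma(y)$, where $\Gamma$ is smooth and even on $\R^{n-m}$ and $|\nabla\Gamma|+\|\Der^2\Gamma\|\le L$.
\end{enumerate}
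Then there is a union $Z$ of $Q^{n-m}$ $1$-graphs such that, with $C=C(n,L)$,
\[
C^{-1}\mu_u\big((B_1\times O)\sim Z\big)\le\int\sum_{i,j}\psi(u_i-u_j)\,\Delta\phi\,d\Leb{m}+Ce .
\]
\end{Lemma}

\begin{proof}
Choose a smooth $\vartheta:O\to[0,1]$ with compact support and $|\nabla\vartheta|\le C$ which equals $1$ near the values of $u$. Fix a unit vector $v\in\R^{n-m}$, and let $f_1\le\dots\le f_Q$ be the numbers $u_i\bullet v$ in increasing order. These functions are Lipschitzian, and almost everywhere the pairs $(f_i,\nabla f_i)$ are a permutation of the pairs $(u_i\bullet v,\nabla(u_i\bullet v))$.

Fix $j$ and put $k=Q+1-2j$. For $0\le\eta\le e$ define
\[
U_\eta(x,t)=kt+\sum_i\big((f_i(x)-t)^2+\eta^2\big)^{1/2},\qquad F_j(x)=U_0(x,f_j(x)).
\]
The slope of $U_0(x,\cdot)$ is at least $1$ to the right of $f_j(x)$ and at most $-1$ to the left. Hence
\begin{equation}\label{U}
U_\eta(x,t)\ge F_j(x)+|t-f_j(x)|,\qquad U_\eta(x,f_j(x))\le F_j(x)+Q\eta .
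\end{equation}
Since $\sum_{i<j}(f_j-f_i)=\sum_j(2j-Q-1)f_j$, we also have
\begin{equation}\label{sumF}
\sum_jF_j=\tfrac12\sum_{i,j}|(u_i-u_j)\bullet v| .
\end{equation}

For $\eta>0$ let $c=c_\eta$ minimize $\int_{B_5}\frac12|\nabla c|^2+U_\eta(x,c)$ among the $W^{1,2}$ functions with boundary values $f_j$. With $\chi(t)=t(t^2+\eta^2)^{-1/2}$, it solves
\begin{equation}\label{EL}
\Delta c=\partial_tU_\eta(x,c)=k-\sum_i\chi(f_i-c).
\end{equation}
Comparing $c$ with $f_j$ and using \eqref{U}, we get
\begin{equation}\label{energy}
\int_{B_5}|\nabla c|^2+|U_\eta(x,c)-F_j|\le Ce .
\end{equation}
As $|\Delta c|\le2Q$, interior estimates show that $c$ is of class $2$ and $|\nabla c|\le C$ on $B_4$. Let $\bar c$ be the mean of $c$ on $B_5$, and put
\[
\varrho=\zeta^2+e,\qquad w=\theta(|x|/4)\,\varrho\,(c-\bar c).
\]
Since $w$ is supported in $B_4$, \eqref{energy} and Poincar\'e's inequality give
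\begin{equation}\label{w}
\|w\|_{W^{2,2}}^2\le C\int|\Delta w|^2\le C\int\phi|\Delta c|^2+Ce .
\end{equation}

For a function $g$ we write
\[
I(g)=\sum_i\chi(f_i-g)\big(\nabla\phi\bullet(\nabla f_i-\nabla g)-\phi\Delta g\big).
\]
Since $\Der^2c$ is not uniformly bounded, we truncate $c$ before testing the first variation.

\textbf{Claim 1.} \emph{If $\lambda\ge1$, $w_\lambda$ is as in \ref{trunc} and $g=\bar c+w_\lambda/\varrho$, then $|I(g)|\le C\lambda$ and $\int I(g)\le C\lambda e$.}

We have $|\nabla\varrho|\le C\varrho^{1/2}$, hence $|\nabla g|\le C\lambda\varrho^{-3/2}$ and $\|\Der^2g\|\le C\lambda\varrho^{-2}$. Also $\phi\le\varrho^2$ and $|\nabla\phi|\le C\varrho^{3/2}$. So $|I(g)|\le C\lambda$. Moreover, if $N=(-\nabla g,v)$, the field $\vartheta(y)\phi(x)N(x)$ has supremum and Lipschitz constant at most $C\lambda$. Let $\ell(x,y)=y\bullet v-g(x)$, so that $\nabla\ell=N$. Then
\[
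\Div_S\big(\chi(\ell)\vartheta\phi N\big)=\chi'(\ell)\vartheta\phi|S(N)|^2+\chi(\ell)\Div_S(\vartheta\phi N).
\]
The first term is nonnegative, so \ref{lipfield} gives $\int\chi(\ell)\Div_S(\vartheta\phi N)\,dW\le C\lambda e$. This integrand is bounded by $C\lambda$. Replacing $\mu$ by $\mu_u$ and applying \eqref{div} turns the integral into $\int I(g)$, with an error of at most $C\lambda e$.

\textbf{Claim 2.} \emph{$\frac12\int\phi|\Delta c|^2\le\int F_j\Delta\phi+Ce$.}

By \eqref{EL} and two integrations by parts,
\[
\int I(c)=\int\phi|\Delta c|^2-\int U_\eta(x,c)\Delta\phi .
\]
On $B_2\cap\{w=w_\lambda\}$ we have $g=c$, hence $I(g)=I(c)$ almost everywhere there. Both functions vanish outside $B_2$, and $|I(c)|\le C$. By Claim 1, \ref{trunc} and \eqref{w},
\[
\int I(c)\le C\lambda e+C\lambda\Leb{m}(\{w\ne w_\lambda\})\le C\lambda e+C\lambda^{-1}\int\phi|\Delta c|^2 .
\]
We fix $\lambda$ so that $C\lambda^{-1}\le\frac12$, and use \eqref{energy} to replace $U_\eta(x,c)$ by $F_j$.

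\textbf{Claim 3.} \emph{There is $g_{v,j}:\R^m\to\R$ with $\Lip g_{v,j}\le1/n$ and $\Lip\nabla g_{v,j}\le1/n$ such that}
\[
C^{-1}\Leb{m}(B_1\cap\{f_j\ne g_{v,j}\})\le\int F_j\Delta\phi+Ce .
\]

As $\varrho\ge L^{-2}$ on $B_1$, Claim 2 and \eqref{w} give
\[
\|c_\eta-\bar c_\eta\|_{W^{2,2}(B_1)}^2\le C\Xi,\qquad\text{where }\Xi=\int F_j\Delta\phi+Ce,
\]
with constants independent of $\eta$. Along a sequence $\eta\to0$, the functions $c_\eta$ converge to some $c_0$, uniformly on $B_1$ and weakly in $W^{2,2}(B_1)$, and the means converge to a number $\bar c_0$. By \eqref{EL}, convexity and \eqref{U},
\[
(c_\eta-f_j)\Delta c_\eta\ge U_\eta(x,c_\eta)-U_\eta(x,f_j)\ge|c_\eta-f_j|-Q\eta .
\]
So $\liminf|\Delta c_\eta|\ge1$ wherever $c_0\ne f_j$, and Fatou's lemma gives $\Leb{m}(B_1\cap\{c_0\ne f_j\})\le C\Xi$. Now extend $c_0-\bar c_0$ to $W^{2,2}(\R^m)$, apply \ref{trunc} with $\lambda=1/n$, and add $\bar c_0$.

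\textbf{Claim 4.} \emph{The lemma holds with $\psi(y)$ replaced by $|y|$.}

The mean of $\sum_l|y\bullet v_l|$ over all orthonormal bases $v_1,\dots,v_{n-m}$ is $\kappa|y|$, with $\kappa>0$ depending only on $n-m$. So for some basis
\[
\sum_l\int\sum_{i,j}|(u_i-u_j)\bullet v_l|\,\Delta\phi\le\kappa\int\sum_{i,j}|u_i-u_j|\,\Delta\phi .
\]
Let $Z$ be the union of the graphs of the functions $\sum_lg_{v_l,j(l)}v_l$, for all maps $j:\{1,\dots,n-m\}\to\{1,\dots,Q\}$. These are $1$-graphs. If $x\in B_1$ lies in none of the exceptional sets of Claim 3 for $v_1,\dots,v_{n-m}$, then all points $(x,u_i(x))$ lie in $Z$. We sum Claim 3 over $j$ and $l$ and use \eqref{sumF}.

\textbf{Claim 5.} \emph{$\big|\int\sum_{i,j}\Gamma(u_i-u_j)\Delta\phi\big|\le Ce$.}

Since $\Gamma$ is even, the integral equals $-2\int\sum_{i,j}\nabla\Gamma(u_i-u_j)\bullet\Der u_i(\nabla\phi)$. The vertical field
\[
X(x,y)=\Big(0,\ \vartheta(y)\phi(x)\sum_j\nabla\Gamma(y-u_j(x))\Big)
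\]
has supremum and Lipschitz constant at most $C$. By \eqref{div}, along the $i$-th sheet
\[
\mathscr{J}_i\Div_SX=\sum_j\nabla\Gamma(u_i-u_j)\bullet\Der u_i(\nabla\phi)+O(|\Der u|^2).
\]
The claim follows from \ref{lipfield} and hypothesis (1). Claims 4 and 5 prove the lemma.
\end{proof}

\section{The weak type estimate}\label{sec:global}

\begin{Theorem}\label{cover}
Suppose $W$ is an $m$ dimensional integral varifold in $\R^n$ with compact support, $\nu$ finite and mass ratios at most $\Lambda$. For every $r>0$ there is a union $Z$ of at most $Cr^{-m}\mu(\R^n)$ $r$-graphs such that
\[
\mu(\R^n\sim Z)\le Cr\big(\nu(\R^n)+\M_W(100r)\big),\qquad C=C(n,\Lambda).
\]
\end{Theorem}

\begin{proof}
By scaling we assume $r=1$. We also assume $W\ne0$, so that $\mathscr{E}=\nu(\R^n)+\M_W(100)$ is positive. Let $Q_0$, $\gamma$ and $\epsilon_0$ be as in \ref{sheets}, and let $0<\epsilon\le\epsilon_0$ be small depending on $n$ and $\Lambda$. We put $\psi(y)=|y|\,\theta(|y|/\gamma)$.

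\emph{The flat balls.} Let $A_0$ be a maximal subset of $D(W)$ with mutual distances at least $1$. It has at most $C\mu(\R^n)$ elements. For $a\in A_0$ we have $\mu(\U(a,50))\ge\bm{\alpha}(m)/3$, so averaging yields a plane $P_a$ with
\[
\int_{\U(a,50)}\|S-P_a\|^2\,dW\le C\iint_{p,q\in\U(a,50)}\|S-T\|^2\,dW(p,T)\,dW(q,S).
\]
These balls have bounded overlap. Hence there are positive numbers $e_a$ with
\[
\int_{\U(a,50)}\|S-P_a\|^2\,dW+\nu(\U(a,50))\le e_a,\qquad\sum_{a\in A_0}e_a\le C\mathscr{E}.
\]
Let $A=A_0\cap\{a:e_a\le\epsilon\}$ and $\Omega=\bigcup_{a\in A}\U(a,1)$. By \ref{lower},
\begin{equation}\label{outside}
\mu(\R^n\sim\Omega)\le C\nu(\R^n)+\Lambda\operatorname{card}(A_0\sim A)\le C\epsilon^{-1}\mathscr{E}.
\end{equation}
Call $a,b\in A$ \emph{neighbours} if $|a-b|\le6$. For neighbours, integration over $\B(a,1)$ gives
\begin{equation}\label{planes}
\|P_a-P_b\|^2\le C(e_a+e_b).
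\end{equation}
Let $E_a$ be the sum of $e_b$ over the neighbours $b$ of $a$, including $a$. Then $E_a\le1$ and $\sum_{a\in A}E_a\le C\mathscr{E}$.

To each $a\in A$ we attach orthonormal coordinates $(x,y)$ centred at $a$ in which $P_a$ is horizontal. Lemma \ref{sheets} provides $Y_a$ and $u^a$. Let $\mu_a$ be the area measure of the graph of $u^a$, and in these coordinates define
\[
\Sigma_a=\R^m\times Y_a,\qquad\omega_a(x,y)=\sum_j\psi(y-u^a_j(x)).
\]
The function $\omega_a$ has supremum and Lipschitz constant at most $C$.

\emph{The partition of unity.} Choose $s_a\in[\frac54,\frac74]$ with $\big||y|-s_a\big|\ge10\gamma$ for all $y\in Y_a$. Fix a smooth positive function $\Psi$ on $[0,\infty)$ with $\Psi(t)=t^{-1/4}$ for $t\ge1$, and put
\[
\tilde\zeta_a=\theta\Big(\frac{|x|}2\Big)\theta\Big(\frac{|y|-s_a}\gamma\Big),\qquad
\zeta_a=\tilde\zeta_a\,\Psi\Big(\sum_{b\in A}\tilde\zeta_b^4\Big),\qquad\phi_a=\zeta_a^4 .
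\]
These functions are supported in $\U(a,3)$, their derivatives up to order $2$ are bounded by $C$, and $\sum_a\phi_a=1$ on $\Omega$.

Let $O$ be a component of $\bigcup_{y\in Y_a}\U(y,4\gamma)$. Any two of its points are joined in $O$ by a path of length at most $1$. The values of $u^a$ in $O$ form a Lipschitzian multiple valued function $u^{a,O}$, and they have distance at least $3\gamma$ from the complement of $O$. The second factor of $\tilde\zeta_a$ is identically $0$ or identically $1$ on $O$. Let $\mathscr{O}_a$ be the family of components where it is $1$. For $O\in\mathscr{O}_a$ pick $y_O\in O$ and put
\[
\phi_{a,O}(x)=\phi_a(x,y_O),\qquad w_{a,O}=\sum_{i,j}\psi(u^{a,O}_i-u^{a,O}_j).
\]
Lemma \ref{local} applies to $u^{a,O}$ and $\phi_{a,O}$, with $e=e_a$ and $L=L(n,\Lambda)$. Let $Z$ be the union of all the graphs obtained in this way. There are at most $C\operatorname{card}A$ of them, and
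\begin{equation}\label{localsum}
C^{-1}\mu(\U(a,1)\sim Z)\le\sum_{O\in\mathscr{O}_a}\int w_{a,O}\,\Delta\phi_{a,O}+Ce_a\quad\text{for }a\in A .
\end{equation}
It remains to sum the right sides.

\textbf{Claim 1.} \emph{If $O\in\mathscr{O}_a$ and $y\in O$, then $|\nabla_x\phi_a(x,y)-\nabla\phi_{a,O}(x)|\le CE_a^{1/2}$.}

Let $b$ be a neighbour of $a$ and $q\in(\R^m\times O)\cap\B(b,3)$. Choose $p\in\Sigma_a$ with $|p-q|<4\gamma$. By \ref{sheets}(1), $\mu_a(\B(p,2\gamma))\ge\bm{\alpha}(m)\gamma^m$. By \ref{sheets}(2) for $a$ and for $b$, it follows that $\mu_b(\B(p,2\gamma))>0$ if $\epsilon$ is small. Hence $\dist(q,\Sigma_b)<7\gamma$, and the second factor of $\tilde\zeta_b$ is constant near $q$.

Thus $\nabla\tilde\zeta_b\in P_b$ throughout $\R^m\times O$. By \eqref{planes}, the derivatives $\partial_y\tilde\zeta_b$ and $\nabla\partial_y\tilde\zeta_b$, taken in the coordinates of $a$, are $O(E_a^{1/2})$ there. So is $\partial_y\nabla_x\phi_a$, and we integrate along a path from $y_O$ to $y$.

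\textbf{Claim 2.} \emph{For $a\in A$,}
\[
\sum_{O\in\mathscr{O}_a}\int w_{a,O}\,\Delta\phi_{a,O}=\int\omega_a\Div_S\nabla\phi_a\,dW+O(E_a).
\]

We apply \ref{lipfield} to $\omega_a\nabla\phi_a$ and then replace $\mu$ by $\mu_a$. With $\nabla^S$ denoting the tangential gradient, this gives
\[
\int\omega_a\Div_S\nabla\phi_a\,dW=-\int\nabla^S\omega_a\bullet\nabla\phi_a\,d\mu_a+O(e_a).
\]
Only sheets in members $O$ of $\mathscr{O}_a$ contribute. On such a sheet the function $\omega_{a,i}(x)=\omega_a(x,u_i^{a,O}(x))$ satisfies $|\nabla\omega_{a,i}|\le C|\Der u^a|$. By Claim 1,
\[
\mathscr{J}_i\,\nabla^S\omega_a\bullet\nabla\phi_a=\nabla\omega_{a,i}\bullet\nabla\phi_{a,O}+O\big(|\Der u^a|^2+E_a^{1/2}|\Der u^a|\big).
\]
Since $\psi$ vanishes outside $\B(0,\gamma)$, we have $\sum_i\omega_{a,i}=w_{a,O}$. An integration by parts proves the claim.

\textbf{Claim 3.} \emph{If $a$ and $b$ are neighbours, then}
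\[
\int_{\B(a,3)\cap\B(b,3)}|\omega_a-\omega_b|\,d\mu\le C(e_a+e_b).
\]

Let $s=(e_a+e_b)^{1/2}$. Take a fixed smooth radial probability density $\varphi$ supported in the unit ball of $P_b$, and define
\[
k(z)=s^{-m}\varphi(P_b(z)/s)\,\psi(P_b^\perp(z)),\qquad\omega(p)=\int k(p-q)\,d\mu(q).
\]
We compare $\omega$ with $\omega_a$. Write $z=(\xi,\upsilon)$ in the coordinates of $a$. By \eqref{planes}, $k$ is supported where $|z|\le1$ and $|\xi|\le Cs$. Both its supremum and its Lipschitz constant in the variable $\upsilon$ are at most $Cs^{-m}$. Moreover
\begin{equation}\label{kernel}
\int k(\xi,\upsilon)\,d\xi=\psi(\upsilon)+O(s^2)\quad\text{for }|\upsilon|\le20 .
\end{equation}
Indeed, $P_b|P_a$ has Jacobian $1+O(s^2)$, and $|P_b^\perp(z)|=|\upsilon|+O(s^2)$ when $|\xi|\le Cs$ and $|\upsilon|\le20$.

Let $\omega'(p)=\int k(p-q)\,d\mu_a(q)$. Since $\int|k(p-q)|\,d\mu_a(p)\le C$ for every $q$, we get from \ref{sheets}(2) that $\int_{\B(a,3)}|\omega-\omega'|\,d\mu_a\le Ce_a$. For $(x,y)\in\B(a,3)$,
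\[
\omega'(x,y)=\int\sum_jk\big(\xi,y-u_j^a(x-\xi)\big)\mathscr{J}_j(x-\xi)\,d\xi .
\]
We replace $\mathscr{J}_j$ by $1$ and $u^a(x-\xi)$ by $u^a(x)$, and use \eqref{kernel}. This gives
\[
|\omega'-\omega_a|(x,y)\le Cs^2+Cs^{-m}\int_{|\xi|\le Cs}\mathscr{G}\big(u^a(x-\xi),u^a(x)\big)+|\Der u^a(x-\xi)|^2\,d\xi .
\]
The integral of the right side over $x\in B_3$ is at most $C(s^2+s\int|\Der u^a|+\int|\Der u^a|^2)\le Cs^2$. Hence $\int_{\B(a,3)}|\omega-\omega_a|\,d\mu_a\le Cs^2$.

The same argument in the coordinates of $b$, with the same kernel $k$, gives $\int_{\B(b,3)}|\omega-\omega_b|\,d\mu_b\le Cs^2$. This proves the claim with $\mu\wedge\mu_a\wedge\mu_b$ in place of $\mu$. The remaining part of $\mu$ has mass at most $Cs^2$ in $\B(a,3)\cap\B(b,3)$, and $\omega_a-\omega_b$ is bounded.

\emph{Conclusion.} For $p\in\bigcup_{a\in A}\B(a,3)$ choose, in a Borel way, $b(p)\in A$ with $p\in\B(b(p),3)$. At such a point
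\[
\sum_a\omega_a\Div_S\nabla\phi_a=\sum_a(\omega_a-\omega_{b(p)})\Div_S\nabla\phi_a+\omega_{b(p)}\Div_S\nabla\sum_a\phi_a .
\]
By Claim 3 the first term on the right has integral at most $C\sum_aE_a\le C\mathscr{E}$. The second is bounded and vanishes on $\Omega$, so its integral is at most $C\mathscr{E}$ by \eqref{outside}, $\epsilon$ being now fixed. Summing \eqref{localsum} and using Claim 2, we obtain $\mu(\Omega\sim Z)\le C\mathscr{E}$. Together with \eqref{outside} this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{bounded}]
By \cite[4.10]{All72} there is $1<s<3/2$ such that the restriction $W$ of $V$ to $\B(0,s)$, regarded as a varifold in $\R^n$, satisfies $\nu(\R^n)\le C\K_1(V)$. Also $\K_1(V)\le2\K(V)$. Theorem \ref{half} bounds $\M_W(100r)$ by $C\K(V)$, and also by $C\K_1(V)\log(2/r)$. So both covering statements follow from \ref{cover}.

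The second fundamental form of an $r$-graph has norm at most $1/r$ almost everywhere, and it agrees with $\mathbf{b}_V$ at $\|V\|$ almost all points of the graph. For $t\ge1$ we take $r=1/t$. For $t<1$ we use $\|V\|(\B(0,1))\le\K_1(V)$. The $L^p$ bound follows by integrating the distribution function.

Under the hypotheses of \ref{bounded}, the mass ratios and the quantity $\K$ of the restriction of $V$ to $\U(0,2)$ are bounded in terms of $n$, $h$ and $M$.
\end{proof}

\begin{Remark}
By isometric embedding, \ref{bounded} and \ref{junction} apply to stationary integral varifolds in a closed Riemannian manifold, with constants depending only on the manifold and the mass. Since $\K(V)\le C\int1+|\mathbf{h}(V,\cdot)|^2\,d\|V\|$, Theorem \ref{main} also applies to almost every time slice of an integral Brakke flow with bounded mass ratios, and its bound is locally integrable in time.
\end{Remark}

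The following examples lie in $\R^3$. Products with $\R^{m-2}$ give examples for all $2\le m<n$.

\begin{Remark}\label{scherk}
Let $\lambda>0$ be small. Scherk's singly periodic minimal surface, scaled by $\lambda$, has bounded area in $\U(0,3)$. It has about $1/\lambda$ periods in $\B(0,1)$, so its curvature exceeds $c/\lambda$ on a set of area at least $c\lambda$. Hence $t^{-1}$ cannot be replaced in \ref{main} by a function that is $o(t^{-1})$.

A triply periodic minimal surface scaled by $\lambda$ has $\K\le C/\lambda$ in $\U(0,2)$, and its curvature exceeds $c/\lambda$ on a subset of $\B(0,1)$ of area at least $c/\lambda$. Hence the constant in \ref{main} must depend on $\Lambda$.
\end{Remark}

\begin{Remark}\label{notL1}
The weak norm in \ref{bounded} cannot be replaced by the $L^1$ norm. The example is a periodic variant of Brakke's \cite[6.1]{Bra78}. For $0<d<1/10$ let $\tau=d^2$ and
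\[
f(s)=\int_\tau^s\theta(3t/d)\,\tau\,(t^2-\tau^2)^{-1/2}\,dt\quad\text{for }s\ge\tau .
\]
Put $s(x)=\dist(x,d\mathbf{Z}^2)$ and $M_d=\{(x,\pm f(s(x))):s(x)\ge\tau\}$. This is a smooth properly embedded surface with area at most $Cd^2$ per period. Where $s\ge d/6$ we have $|f''|+|f'|/s\le C$. Where $s\le d/6$ the surface is a catenoid, with principal curvatures $\pm\tau/s^2$. So its mean curvature and its area in $\U(0,3)$ are bounded independently of $d$, while
\[
\int_{M_d\cap\B(0,1)}\|\mathbf{b}_{M_d}\|\,d\Haus{2}\ge c\,d^{-2}\int_\tau^{d/6}\frac{\tau}{s}\,ds=c\log\frac1{6d}\to\infty\quad\text{as }d\to0 .
\]
\end{Remark}

\begin{Remark}
Two questions are left open. We do not know whether the logarithm in \ref{main}(2) is necessary, nor whether an $L^1$ bound holds for \emph{stationary} integral varifolds.
\end{Remark}

\end{document}
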